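\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\triv}{triv}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}

\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sil}{\mathbb S}
\newcommand{\Ph}{\mathbb P_{\mathrm h}}
\newcommand{\Sh}{\mathbb S_{\mathrm h}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
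\newcommand{\pnf}{\mathcal P(\mathbb N)/\fin}
\newcommand{\rs}{{\restriction}}

\title[The Calkin algebra and Martin's Axiom]
{Outer automorphisms of the Calkin algebra and Martin's Axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Martin's Axiom with $\mathfrak c=\aleph_2$ does not imply that every
automorphism of the Calkin algebra is inner. It has a model in which
the outer automorphism group of the Calkin algebra is isomorphic to
$(\mathbb R,+)$, while every automorphism of $\pnf$ is trivial.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the automorphisms of the Calkin algebra in models
of Martin's Axiom (MA). The Calkin algebra is the quotient
$\cQ=\cB/\cK$ of the bounded operators on $\ell_2(\N)$ by the compact
operators. We write $\pi$ for the quotient map and $\Out(\cQ)$ for the
group of $*$-automorphisms of $\cQ$ modulo the inner ones. The
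commutative counterpart of $\cQ$ is $\pnf$, and an automorphism of
$\pnf$ is {\em trivial\/} if it comes from a bijection between
cofinite subsets of $\N$.

Brown, Douglas and Fillmore \cite{BDF} asked whether $\cQ$ has an
outer automorphism. Phillips and Weaver \cite{PW} showed that it does
under CH, and Farah \cite{Farah} showed that it does not under the
Open Coloring Axiom. Outer automorphisms already exist if
$\mathfrak d=\aleph_1$ and $2^{\aleph_0}<2^{\aleph_1}$ (Farah and
Geschke, see \cite[\S1]{Farah}), and Coskey and Farah \cite{CF}
extended this to many other coronas. Farah and Shelah \cite{FS} showed
that these two assumptions are compatible with all automorphisms of
$\pnf$ being trivial (see also \cite{Ghasemi} and the survey
\cite{FGVV}).

All of these constructions of outer automorphisms are recursions of
length $\omega_1$. They need $\mathfrak d=\aleph_1$, and their
hypotheses yield more than $\mathfrak c$ automorphisms. This leaves
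two questions. Does $\mathrm{MA}+\neg\mathrm{CH}$ imply that all
automorphisms of $\cQ$ are inner? If $\cQ$ has an outer automorphism,
must it have more than $\mathfrak c$ of them? For $\pnf$ the first
question was answered by Veli\v ckovi\'c \cite{Vel93}, and the second
was raised in \cite[Question 3.1]{ShSt} and answered by Stepr\=ans
\cite{Step}. To our knowledge both have remained open for $\cQ$. We
answer both in the negative. It is consistent, relative to ZFC, that
MA holds, $\mathfrak c=\aleph_2$, and $\Out(\cQ)$ is isomorphic to
$(\mathbb R,+)$ as an abstract group. In the same model all
automorphisms of $\pnf$ are trivial. If we start from PFA, then the
model also satisfies the Bounded Proper Forcing Axiom (BPFA).

We take the method from Dow \cite{Dow}, who builds on
\cite{Vel93,ShSt,Step}. One forces over a model of PFA with partial
functions whose undefined part obeys a growth condition, ordered by
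almost inclusion. This preserves MA and adds a non-trivial object. All
other automorphisms are then analyzed in an auxiliary
$\omega^\omega$-bounding extension, in which the generic filter is
glued into a total function. With a suitable poset Dow obtains a
non-trivial regular closed copy of $\N^*$, and he rules out
non-trivial automorphisms of $\pnf$ by testing how a name responds to
the value at a single coordinate.

We change the poset in two ways. The undefined part is measured by the
harmonic series, and this makes the generic object an automorphism of
$\cQ$. Summable errors are ignored, not just finite ones, and this
keeps $\pnf$ rigid.

\section{Preliminaries}

We need one poset and some of its products, so we define them
together.

\begin{definition}
A {\em frame\/} consists of
\begin{enumerate}
\item a countable set $\Lambda$, divided into finitely many parts,
\item a measure $\mu$ on $\mathcal P(\Lambda)$ such that
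$0<\mu(\{k\})\le 1$ for all $k$ and each part has infinite measure,
\item finite sets $\Sigma_k$ $(k\in\Lambda)$ with at least two
elements each.
\end{enumerate}
A subset of $\Lambda$ is {\em large\/} if it has infinite measure in
every part. A {\em condition\/} is a partial function $p$ on $\Lambda$
with $p(k)\in\Sigma_k$ whose free set
$\fr(p)=\Lambda\setminus\dom(p)$ is large. Let $\delta(p,q)$ be the
set of $k\in\dom(p)$ at which $q$ is undefined or differs from $p$.
The poset $\PP$ is the set of conditions, with $q\le p$ if
$\mu(\delta(p,q))<\infty$.

The {\em harmonic frame\/} has the single part $\N$, with
$\mu(\{k\})=1/(k+1)$ and $\Sigma_k=\{0,1\}$. Its poset is denoted
$\Ph$.
\end{definition}

Each $\PP$ is $\sigma$-closed. Indeed, identify $\Lambda$ with $\N$
and let $p_0\ge p_1\ge\cdots$. Choose $0=n_0<n_1<\cdots$ so that
$\fr(p_j)\cap[n_j,n_{j+1})$ has measure at least $1$ in each part and
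$\mu(\delta(p_i,p_j)\setminus n_j)\le2^{-j}$ for $i\le j$. Then
$\bigcup_jp_j\rs[n_j,n_{j+1})$ is a lower bound.

By a {\em partition\/} we mean a partition
$E=\langle E_n:n\in\N\rangle$ of $\N$ into consecutive finite
intervals. As in \cite{Farah}, $E\le^*E'$ means that almost every
$E_n\cup E_{n+1}$ is contained in some $E'_m\cup E'_{m+1}$. Any family
of fewer than $\mathfrak b$ partitions has an upper bound. For
$c\subset\N$ let
\[
\cD_c[E]=\prod_{n\in c}\cB(\ell_2(E_n))\subset\cB,\qquad
\cD[E]=\cD_\N[E].
\]
Let $\mathcal F[E]=\pi(\cD[E^0]+\cD[E^1])$, where $E^0$ and $E^1$ have
the intervals $E_{2n}\cup E_{2n+1}$ and $E_{2n-1}\cup E_{2n}$
respectively (with $E_{-1}=\emptyset$). We identify $\ell_\infty$ with
the diagonal operators. The unit ball $\cB_1$ carries the strong
operator topology, which is Polish. A {\em lifting\/} of a map $\Psi$
into $\cQ$ is a map $\Theta$ into $\cB$ with $\pi\circ\Theta=\Psi$. An
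automorphism of $\cQ$ is {\em inner on\/} $\cD\subset\cB$ if it agrees
on $\pi(\cD)$ with $\Ad v$ for some unitary $v\in\cQ$. We use the
following known theorems of ZFC.

\begin{proposition}\label{known}
\mbox{}
\begin{enumerate}
\item {\rm\cite[Lemma 1.2]{Farah}} Every element of $\cQ$ lies in some
$\mathcal F[E]$.
\item {\rm\cite[Lemma 1.6]{Farah}} For a unitary $u\in\ell_\infty$,
$\pi(u)$ commutes with $\pi(\cD[E])$ if and only if the diameter of
$\{u(i):i\in E_n\}$ tends to $0$.
\item {\rm\cite[\S6]{Farah}} Let $|E_n|=n+1$, let $c$ be infinite, and
let $\Phi$ be an automorphism of $\cQ$. If $\Phi\circ\pi$ has a Borel
lifting on the unit ball of $\cD_c[E]$, then $\Phi$ is inner on
$\cD_c[E]$.
\item {\rm\cite{JP}} The algebra $\pi(\ell_\infty)$ is maximal abelian
in $\cQ$.
\item {\rm\cite{Vel86}} If an isomorphism from $\mathcal P(a)/\fin$
onto $\mathcal P(b)/\fin$ lifts to a Borel map from $\mathcal P(a)$ to
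$\mathcal P(b)$, then it is induced by a bijection between cofinite
subsets of $a$ and $b$.
\end{enumerate}
\end{proposition}

The next definition is a real-valued form of the coherent families of
unitaries in \cite{Farah} and of the inverse limit in \cite{CF}. For
$h:\N\to\mathbb R$ and finite $I$, let
$\osc(h,I)=\max_{i,j\in I}|h(i)-h(j)|$, and let $u_h=\pi(e^{ih})$.

\begin{definition}
Let $\cO$ be the space of real sequences $h$, not necessarily bounded,
with $h(n+1)-h(n)\to0$. Let $\cO_E$ consist of those $h\in\cO$ with
$\osc(h,E_n)\to0$. A {\em thread\/} is a family
$\mathbf h=\langle h_E\rangle_E$ of members of $\cO$, indexed by all
partitions, such that $h_E-h_{E'}\in\cO_E$ whenever $E\le^*E'$. We
identify $\mathbf h$ and $\mathbf h'$ if $h_E-h'_E\in\cO_E$ for all
$E$. The threads form a real vector space $\cL$, and the constant
threads form a subspace $\cL_0$.
\end{definition}

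If $h\in\cO_E$, then $\osc(h,E_n\cup E_{n+1})\to0$. Hence $u_h$
commutes with $\mathcal F[E]$, and $\cO_{E'}\subset\cO_E$ whenever
$E\le^*E'$. Conversely, if $h\in\cO$ and $u_h$ commutes with
$\pi(\cD[E])$, then $h\in\cO_E$. This follows from Proposition
\ref{known}(2), because the steps of $h$ are eventually too short to
pass from one branch of the logarithm to another.

\begin{lemma}\label{threads}
For a thread $\mathbf h$, let $\Phi_{\mathbf h}$ be equal to
$\Ad u_{h_E}$ on $\mathcal F[E]$ for each $E$. Then
$\mathbf h\mapsto\Phi_{\mathbf h}$ induces an embedding of the group
$\cL/\cL_0$ into $\Out(\cQ)$.
\end{lemma}

\begin{proof}
If $a\in\mathcal F[E]$, then $\Ad u_{h_{E'}}(a)$ is the same for all
$E'\ge^*E$. So $\Phi_{\mathbf h}(a)$ is the eventual value of this
net. It follows that $\Phi_{\mathbf h}$ is a well-defined
$*$-endomorphism and that
$\Phi_{\mathbf h+\mathbf h'}=\Phi_{\mathbf h}\Phi_{\mathbf h'}$. In
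particular it is an automorphism. If it is the identity, then
$h_E\in\cO_E$ for all $E$, so $\mathbf h=0$.

Constant threads give inner automorphisms. Suppose conversely that
$\Phi_{\mathbf h}=\Ad v$. Since $\Phi_{\mathbf h}$ fixes
$\pi(\ell_\infty)$ pointwise, $v=\pi(u)$ for a unitary
$u\in\ell_\infty$. It also fixes the image of the unilateral shift, so
$u(n+1)\overline{u(n)}\to1$. Thus $u=e^{ih}$ for some $h\in\cO$, and
$\mathbf h$ is the constant thread $h$.
\end{proof}

\begin{theorem}\label{outer}
The poset $\Ph$ forces that $\cL\ne\cL_0$, and hence that $\cQ$ has an
outer automorphism.
\end{theorem}

\begin{proof}
Say that $p$ is {\em $E$-thin\/} if $\mu(\fr(p)\cap E_n)\to0$. We
first check that every $p$ is contained in an $E$-thin condition. Put
$m_n=\mu(\fr(p)\cap E_n)$ and let $\varepsilon>0$. Then
$\sum_n\min(m_n,\varepsilon)=\infty$, and for all large $n$ some
subset of $\fr(p)\cap E_n$ has measure between
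$\min(m_n,\varepsilon)$ and $2\varepsilon$. Use
$\varepsilon=1,1/2,1/3,\ldots$ on successive stretches of $n$, each
long enough to collect measure $1$. This gives $a\subset\fr(p)$ of
infinite measure with $\mu(a\cap E_n)\to0$. Any extension of $p$ with
free set $a$ is $E$-thin.

Define $h_p\in\cO$ by
\[
h_p(n)=\mu\bigl(p^{-1}(1)\cap[0,n)\bigr).
\]
If $p$ is $E$-thin and $q\le p$, then
\[
\osc(h_q-h_p,E_n)\le
\mu\bigl(E_n\cap(\fr(p)\cup\delta(p,q))\bigr)\longrightarrow0 .
\]
Let $G$ be generic. No partitions are added, so for each $E$ we can
choose an $E$-thin $p\in G$ and put $h_E=h_p$. Since $G$ is directed,
this is a thread $\mathbf h$ which does not depend on the choices.

If $\mathbf h\in\cL_0$, then some $p$ forces that $\mathbf h$ is the
constant thread $h$, for some $h$ in the ground model. Choose $E$ with
$\mu(\fr(p)\cap E_n)\ge1$ for all $n$, and then choose $a$ as above.
For $i<2$ let $q_i$ extend $p$ by the value $i$ on
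$\fr(p)\setminus a$. Both conditions are $E$-thin, so
$h_{q_0}-h$ and $h_{q_1}-h$ are in $\cO_E$. But
$\liminf_n\osc(h_{q_1}-h_{q_0},E_n)\ge1$, a contradiction.
\end{proof}

In Section \ref{aux} we isolate a consequence $(*)$ of PFA and show
that it is consistent relative to ZFC. Our remaining results describe
the extension $W$ of a model of $(*)$ by $\Ph$.

\begin{theorem}
In $W$, MA holds and $\mathfrak c=\aleph_2$. If the ground model
satisfies PFA, then $W$ satisfies BPFA.
\end{theorem}

\begin{theorem}
In $W$, every automorphism of $\pnf$ is trivial.
\end{theorem}

\begin{theorem}
In $W$, the group $\Out(\cQ)$ is isomorphic to $(\mathbb R,+)$.
\end{theorem}

They appear below as Theorems \ref{MA}, \ref{rigid} and \ref{main}.

\section{The auxiliary poset $\Sil$}\label{aux}

Fix a frame. Let $\Sil$ be its set of conditions ordered by
$\supseteq$, a version of Silver forcing. Let $[p]$ be the compact set
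of total extensions of $p$ in $\prod_k\Sigma_k$. The conditions that
either contain $p$ or disagree with $p$ somewhere are dense. So a
generic filter for $\Sil$ has the form $\{p:p\subset\gamma\}$ for a
total function $\gamma$, which we also call generic.

If $q\le p$ in $\PP$, then $p\sqcup q=p\cup(q\rs\fr(p))$ contains $p$
and is equivalent to $q$ in $\PP$. Hence every dense open subset of
$\PP$ is dense in $\Sil$, and
\[
G_\gamma=\{p\in\PP:q\le p\text{ for some condition }q\subset\gamma\}
\]
is $\PP$-generic. The step from $V[G_\gamma]$ to $V[\gamma]$ takes the
place of the poset $\PP(\mathfrak F)$ of \cite{ShSt,Dow}. Permuting
the sets $\Sigma_k$, for $k$ in a set of finite measure, is an
automorphism of $\Sil$ that sends each condition to a $\PP$-equivalent
one. If this is done in $V$, then the image $\gamma'$ of $\gamma$ is
generic and
\begin{equation}\label{same}
V[\gamma']=V[\gamma],\qquad G_{\gamma'}=G_\gamma .
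\end{equation}
This applies in particular to finite modifications of $\gamma$.

The next two lemmas are the usual fusion and category arguments.

\begin{lemma}\label{fusion}
The poset $\Sil$ is proper. For each name $\dot y$ for an element of
$\N^\N$, there are densely many $q$ for which some continuous
$F:[q]\to\N^\N$ satisfies $q\Vdash\dot y=F(\dot\gamma)$. In
particular $\Sil$ is $\omega^\omega$-bounding.
\end{lemma}

\begin{proof}
Let $D_n$ $(n\in\N)$ be dense open sets. Suppose that we have $p_n$
and a finite $w_n\subset\fr(p_n)$. Treating the assignments $s$ of
values to $w_n$ one at a time, find $p_{n+1}\supset p_n$ with
$w_n\subset\fr(p_{n+1})$ and $p_{n+1}\cup s\in D_n$ for all $s$. Let
$w_{n+1}\supset w_n$ be a finite subset of $\fr(p_{n+1})$ of measure
at least $n$ in each part. Then $q=\bigcup_np_n$ is a condition, and
the finitely many $p_{n+1}\cup s$ are predense below $q$. For
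properness, use the dense open sets of a countable elementary submodel
and choose each $p_n$ in it. To get $F$, let $D_n$ consist of the
conditions deciding $\dot y(n)$. The range of $F$ is compact.
\end{proof}

\begin{lemma}\label{category}
Let $\Omega$ be comeager in $[p]$ and let
$a_1,\ldots,a_m\subset\fr(p)$ have infinite measure. There is a
condition $q\supset p$ such that $[q]\subset\Omega$ and each
$a_i\cap\fr(q)$ has infinite measure.
\end{lemma}

\begin{proof}
Let $\Omega\supset\bigcap_nO_n$ with each $O_n$ dense open. At stage
$n$, reserve as free a new finite set of measure at least $1$ in each
$a_i$ and each part. Then assign values to finitely many more
coordinates so that every assignment to the reserved coordinates
determines a subset of $O_n$.
\end{proof}

An {\em open graph\/} on a Polish space $Y$ is a symmetric irreflexive
open subset of $Y^2$. A set $Z\subset Y$ is {\em countably
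chromatic\/} if it is a countable union of independent sets. Fix a
countable base for $Y$. A {\em code\/} is a set $\mathcal U$ of basic
open sets that contains $U$ or $U'$ whenever $U\times U'$ consists of
edges. The codes form a compact metrizable space. Each code gives a
closed independent set $Y\setminus\bigcup\mathcal U$, and every
independent set is contained in one of these. Two partial functions
from $\N$ to $\N$ are {\em incompatible\/} if they differ at a point of
their common domain. This is an example of an open graph.

\begin{definition}
The statement $(*)$ is the conjunction of MA, $\mathfrak c=\aleph_2$
and the following, where (a) and (b) are asserted for all frames.
\begin{enumerate}
\item[(a)] The intersection of $\aleph_1$ dense open subsets of $\PP$
is dense.
\item[(b)] For each open graph on a Polish space $Y$, $\Sil$ forces
the following. If $Z\in V[G_{\dot\gamma}]$ is a subset of $Y$ with no
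uncountable clique in $V[G_{\dot\gamma}]$, then $Z$ is countably
chromatic in $V[\dot\gamma]$.
\item[(c)] If $f_\alpha$ $(\alpha<\omega_1)$ are pairwise incompatible
partial injections from $\N$ to $\N$, then for some $x\in2^\N$
uncountably many of the functions $x\circ f_\alpha$ are pairwise
incompatible.
\end{enumerate}
\end{definition}

\begin{proposition}
PFA implies $(*)$. If ZFC is consistent, then so is
$\mathrm{ZFC}+(*)$.
\end{proposition}

\begin{proof}
An {\em instance\/} of (a) consists of a frame, a condition $\bar p$
and dense open sets $D_\alpha\subset\PP$ $(\alpha<\omega_1)$. An
instance of (b) consists of a frame, a condition $\bar p$, an open
graph, and a set $Z^*\subset\PP\times Y$, closed under strengthening
the first coordinate, such that $\bar p$ forces in $\Sil$ that
\[
Z=\{y:(p,y)\in Z^*\text{ for some }p\subset\dot\gamma\}
\]
is not countably chromatic. A {\em solution\/} consists of conditions
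$p_\alpha\supset\bar p$ $(\alpha<\omega_1)$ and a lower bound $q$ for
them in $\PP$. In case (a) we require $p_\alpha\in D_\alpha$. In case
(b) we require $(p_\alpha,y_\alpha)\in Z^*$ for some pairwise adjacent
points $y_\alpha$. Instances and solutions of (c) have the evident
meaning.

If all instances have solutions, then (a)--(c) hold. Only (b) needs
comment. If $\bar p$ forces that the $\PP$-name $\dot Z$ is a
counterexample, let $Z^*=\{(p,y):p\Vdash_\PP y\in\dot Z\}$. Given a
solution, $\bar p\sqcup q$ forces that $\dot Z$ contains an
uncountable clique from $V$, which is a contradiction.

We regard an instance as a set $I\subset H(\omega_1)$. Being an
instance is a first-order property of $(H(\omega_1),\in,I)$. For (b)
this follows from Lemma \ref{fusion}. The requirement is that, for
each $p\supset\bar p$ and each continuous map from $[p]$ to sequences
of codes, there is $(p',y)\in Z^*$ such that $p'\supset p$ and $p'$
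forces $y$ out of each of the coded closed sets. For each one of these
sets this says that $p'$ forces $\dot\gamma$ into a certain open set
$O$, that is, that the conditions $r$ with $[r]\subset O$ are dense
below $p'$.

We claim that under CH every instance acquires a solution in an
extension by a proper poset of size $\aleph_1$. We use Todorcevic's
theorem \cite[Theorem 4.4]{Tod}: under CH, if $Z$ is not countably
chromatic for an open graph, then some ccc poset of size $\aleph_1$
adds an uncountable clique in $Z$.

For (a), force with $\Sil$ below $\bar p$ and choose
$p_\alpha\in D_\alpha$ with $\bar p\subset p_\alpha\subset\gamma$. For
(b), force with $\Sil$ below $\bar p$, which preserves CH, and add an
uncountable clique $\{y_\alpha:\alpha<\omega_1\}\subset Z$. Then choose
$p_\alpha$ with $(p_\alpha,y_\alpha)\in Z^*$ and
$\bar p\subset p_\alpha\subset\gamma$. In both cases finite
intersections of the sets $\fr(p_\alpha)$ are large. So the usual
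$\sigma$-centered poset adds a large set $a$ almost contained in all
of them, and $q=\gamma\rs(\Lambda\setminus a)$ is a lower bound.

For (c), add a Cohen real $x$. By Todorcevic's theorem it suffices to
show that $\{x\circ f_\alpha:\alpha<\omega_1\}$ is not countably
chromatic. Otherwise one Cohen condition $s$ forces that the
$x\circ f_\alpha$ are pairwise compatible for $\alpha$ in some
uncountable ground model set. Choose $\alpha\ne\beta$ in that set with
$f_\alpha^{-1}\rs\dom(s)=f_\beta^{-1}\rs\dom(s)$, and choose $n$ with
$f_\alpha(n)\ne f_\beta(n)$. Neither value is in $\dom(s)$, so an
extension of $s$ separates them. This contradiction proves the claim.

PFA implies MA and $\mathfrak c=\aleph_2$. Under PFA, given an
instance, first collapse $\mathfrak c$ to $\aleph_1$ with countable
conditions. This does not change $H(\omega_1)$, so we still have an
instance, and we follow with the poset from the claim. A filter
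meeting $\aleph_1$ suitable dense sets yields a solution in $V$.

For the consistency statement, assume GCH and $\diamondsuit$ on the
ordinals of cofinality $\omega_1$ below $\omega_2$. Iterate proper
posets of size $\aleph_1$ with countable supports for $\omega_2$
steps. Each intermediate model $V^\alpha$ satisfies CH. When the
diamond sequence names an instance in $V^\alpha$ we force a solution,
and we use the other stages to obtain MA. If $I$ is an instance in the
final model, then there is an $\alpha$ at which $I\cap V^\alpha$ is
guessed and
\[
(H(\omega_1)^{V^\alpha},\in,I\cap V^\alpha)\prec(H(\omega_1),\in,I).
\]
So $I\cap V^\alpha$ is an instance in $V^\alpha$, and the solution
added for it is a solution for $I$.
\end{proof}

From now on $V$ satisfies $(*)$.

\begin{lemma}\label{directed}
In $V[G_\gamma]$, every subset of $G_\gamma$ of size at most
$\aleph_1$ has a lower bound in $G_\gamma$. In $V[\gamma]$, every
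countable subset of $G_\gamma$ has a lower bound in $G_\gamma$.
\end{lemma}

\begin{proof}
By (a), a set $X$ of the first kind is in $V$, and some $q\in G_\gamma$
is below or incompatible with each member of $X$. This $q$ is a lower
bound. By properness, a set of the second kind is contained in
$X\cap G_\gamma$ for some countable $X\in V$.
\end{proof}

We write $g$ for a generic function for the poset $\Sh$ of the
harmonic frame, and we put $W=V[G_g]$, so that
$V\subset W\subset V[g]$. Any condition can be placed in $G_g$. Thus
whatever we prove about $W$ is forced by $\Ph$.

\begin{theorem}\label{MA}
In $W$, MA holds and $\mathfrak c=\aleph_2$. If $V$ satisfies PFA,
then $W$ satisfies BPFA.
\end{theorem}

\begin{proof}
The poset $\Ph$ has size $\aleph_2$, and by (a) it adds no
$\omega_1$-sequences of ordinals. So $V$ and $W$ have the same
cardinals and the same $H(\omega_2)$, which gives the first assertion.
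By \cite{Bagaria}, BPFA says that any $\Sigma_1$ statement with
parameters in $H(\omega_2)$ that can be forced by a proper poset is
true in $H(\omega_2)$. A proper extension of $W$ is a proper extension
of $V$, so BPFA passes from $V$ to $W$.
\end{proof}

\section{Borel liftings on infinitely many blocks}

In this section we find Borel liftings in $W$. Clause (b) only
supplies them with a parameter from the auxiliary extension, and the
main work is to remove that parameter. The graph in the proof is
adapted from \cite{Farah}, and Step 3 is a form of the stabilizer
argument of \cite{Vel86,Farah}.

\begin{theorem}\label{local}
In $W$, let $A_n$ $(n\in\N)$ be non-zero finite-dimensional
C$^*$-algebras, and let $\Psi:\prod_nA_n\to\cQ$ be a $*$-homomorphism
that vanishes on $\bigoplus_nA_n$. There is an infinite $c\subset\N$
such that $\Psi$ has a Borel lifting on the unit ball of
$\prod_{n\in c}A_n$, taken with the product topology.
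\end{theorem}

\begin{proof}
Let $\bar p\in\Ph$ force that $\dot\Psi$ is such a homomorphism. Add
to the harmonic frame a second part, a copy of $\N$ with the counting
measure. On this part let $\Sigma_n$ be a finite $2^{-n}$-dense subset
of the unit ball of $A_n$ that contains $0$ and $1$. The conditions of
the new frame are pairs $(p,x)$. We regard $x$ as an element of
$\prod_nA_n$ which is $0$ off its domain, and we write $1_d$ for the
unit of $\prod_{n\in d}A_n$. Let $\gamma$ be generic for this frame
with $\bar p\subset\gamma$, and let $g$ be its first part. Then
$G_\gamma=G_g\times G'$, where $G'$ is ordered by $\supseteq^*$. Let
$\Psi$ be the value of $\dot\Psi$ under $G_g$.

\medskip
\noindent{\em Step 1: an analytic description of $\Psi$ on $G'$.}
Let $Y$ be the closed set of pairs $(P,T)\in\cB_1^2$ such that $P$ is
a projection and $T=PTP$. For $\ell\ge1$, join $(P,T)$ to $(P',T')$ in
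the $\ell$-th graph if
\[
\max\bigl(\|TP'-PT'\|,\ \|T'P-P'T\|\bigr)>1/\ell .
\]
This is an open graph, since multiplication is continuous on $\cB_1$
and the norm is lower semicontinuous. In $V[G_\gamma]$ choose, for
each $x\in G'$, a pair $(P_x,T_x)\in Y$ with
$\pi(P_x)=\Psi(1_{\dom(x)})$ and $\pi(T_x)=\Psi(x)$.

These pairs contain no uncountable clique in $V[G_\gamma]$. To see
this, let $X\subset G'$ have size $\aleph_1$. By Lemma \ref{directed}
some $z\in G'$ almost extends every $x\in X$. So the operators
$K_x=T_x-P_xT_z$ and $K'_x=T_x-T_zP_x$ are compact for $x\in X$, and
\[
T_xP_y-P_xT_y=K_xP_y-P_xK'_y\qquad(x,y\in X).
\]
Give $\cK$ the norm topology and the projections the strong topology.
The right side is a norm-continuous function of the triples
$(K_x,K'_x,P_x)$ and $(K_y,K'_y,P_y)$, and it is $0$ when $x=y$. The
triples lie in a separable metric space. So there are distinct
$x,y\in X$ whose pairs are not joined.

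By (b) and Lemma \ref{directed}, in $V[\gamma]$ there is a code for a
closed set $Y_\ell$, independent in the $\ell$-th graph, such that
every $x\in G'$ is almost extended by some $y\in G'$ with
$(P_y,T_y)\in Y_\ell$. For a projection $\bar P$, let $\cR(\bar P)$ be
the set of $R\in\cB_1$ such that for each $\ell$ there is
$(P,T)\in Y_\ell$ with
\begin{equation}\label{defR}
\pi(P\bar P)=\pi(\bar P)\quad\text{and}\quad
\|\pi(T\bar P-R)\|\le1/\ell .
\end{equation}

Suppose that $x\in G'$ and $\pi(\bar P)=\Psi(1_{\dom(x)})$. We claim
that $\cR(\bar P)$ is the set of contractions that lift $\Psi(x)$.
Given $\ell$, take $y$ as above. Then $\pi(P_y\bar P)=\pi(\bar P)$ and
$\pi(T_y\bar P)=\Psi(x)$, so every such contraction is in
$\cR(\bar P)$. Conversely, let $R$ and $(P,T)\in Y_\ell$ satisfy
(\ref{defR}). We have $\|TP_y-PT_y\|\le1/\ell$ and
$\pi(P)\Psi(x)=\Psi(x)$. Multiplying on the right by $\bar P$ gives
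$\|\pi(T\bar P)-\Psi(x)\|\le1/\ell$. Hence
$\|\pi(R)-\Psi(x)\|\le2/\ell$, and the claim follows.

\medskip
\noindent{\em Step 2: passing to the ground model.}
By Lemma \ref{fusion} there is $r_0=(p,x_0)$ with $p\supset\bar p$
which forces that codes for such sets $Y_\ell$ are given by a fixed
continuous function of $\dot\gamma$. Choose $d\subset\fr(x_0)$ so that
both $d$ and $\fr(x_0)\setminus d$ are infinite. By extending $p$ we
may assume that it forces $\dot\Psi(1_{\dom(x_0)\cup d})=\pi(\bar P)$
for a projection $\bar P\in V$. For any $\gamma\in[r_0]$, let
$\cR_\gamma$ be the set $\cR(\bar P)$ computed from the codes attached
to $\gamma$. The relation $R\in\cR_\gamma$ is analytic. By Step 1, for
each $x\in\prod_{n\in d}\Sigma_n$,
\begin{equation}\label{forced}
(p,x_0\cup x)\Vdash_\Sil\
\cR_{\dot\gamma}=\{R\in\cB_1:\pi(R)=\dot\Psi(x_0)+\dot\Psi(x)\}.
\end{equation}

Call $\gamma\in[r_0]$ {\em good\/} if $\cR_\gamma\ne\emptyset$ and
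$\cR_\gamma-\cR_{\gamma'}\subset\cK$ for each $\gamma'\in[r_0]$ with
$\gamma'=^*\gamma$. By (\ref{same}) and (\ref{forced}), each
$(p,x_0\cup x)$ forces that $\dot\gamma$ is good. The set of good
points is the intersection of an analytic and a coanalytic set, so it
has the Baire property. We claim that it is comeager. Otherwise Lemma
\ref{category}, applied in a basic open set, gives $r\supset r_0$ such
that $\fr(r)\setminus d$ is large and no point of $[r]$ is good. We
may extend $r$ so that $d\subset\dom(r)$. The statement that no point
of $[r]$ is good is $\boldsymbol\Pi^1_2$, so by Shoenfield's theorem
it holds in the extension by $\Sil$. But $r$ forces that $\dot\gamma$
is good.

\medskip
\noindent{\em Step 3: separating the variables.}
We continue in $V$. By the Jankov--von Neumann theorem
\cite[18.1]{Kechris} there is a Baire measurable $F:[r_0]\to\cB_1$
with $F(\gamma)\in\cR_\gamma$ whenever $\cR_\gamma\ne\emptyset$. For
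an assignment $s$ to finitely many coordinates in $\fr(r_0)$, let
$\gamma[s]$ be $\gamma$ overwritten by $s$, and put
\[
\Delta_s(\gamma)=F(\gamma[s])-F(\gamma).
\]
The map $\gamma\mapsto\gamma[s]$ is continuous and open. So $\Delta_s$
is Baire measurable and takes values in $\cK$ on a comeager set. There
it is also Baire measurable for the norm topology, because $\cK$ is
separable and closed balls are strongly closed. Hence there is a
comeager set $\Omega$ of good points on which $F$ is strongly
continuous and every $\Delta_s$ is a norm-continuous map into $\cK$.
By Lemma \ref{category}, choose $r_1\supset r_0$ such that
$[r_1]\subset\Omega$, $\fr(r_1)\cap d$ is infinite, and
$\fr(r_1)\setminus d$ is large. Fix a point $o\in[r_1]$.

Choose disjoint finite sets $w_k\subset\fr(r_1)$ recursively. For even
$k$, $w_k$ is a singleton contained in $d$. For odd $k$, $w_k$ is
disjoint from $d$ and has measure at least $1$ in each part. We also
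require that
\[
\|\Delta_s(\gamma)-\Delta_s(o)\|\le2^{-k}
\]
whenever $s$ is an assignment to $w_k$ and $\gamma$ agrees with $o$
off $\bigcup_{j>k}w_j$. By continuity at $o$, this only asks that the
later sets avoid some finite set. Let $r=(q,x_1)$ be the restriction
of $o$ to the complement of $\bigcup_kw_k$, and let $c=\bigcup_kw_{2k}$.

For $\gamma\in[r]$, let $\gamma^k$ be $\gamma$ with its values on
$\bigcup_{j<k}w_j$ reset to those of $o$. Then
$F(\gamma^k)-F(\gamma^{k+1})=\Delta_{\gamma\rs w_k}(\gamma^{k+1})$,
and this differs from $\Delta_{\gamma\rs w_k}(o)$ by a compact
operator of norm at most $2^{-k}$. Also $F(\gamma^k)\to F(o)$
strongly. Summing over $k$, we get
\[
F(\gamma)-F(o)-\sum_k\Delta_{\gamma\rs w_k}(o)\in\cK ,
\]
where the series converges strongly. Write the points of $[r]$ as
$(x,\tau)$, where $x$ is the restriction to $c$ and $\tau$ is the
rest, and fix one value $\tau_0$ of $\tau$. Each term of the series
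depends on only one of $x$ and $\tau$. Therefore
\begin{equation}\label{split}
F(x,\tau)-F(0,\tau)-F(x,\tau_0)+F(0,\tau_0)\in\cK
\quad\text{for all }(x,\tau)\in[r].
\end{equation}

\medskip
\noindent{\em Step 4: the lifting.}
The function $\Theta(x)=F(x,\tau_0)-F(0,\tau_0)$ is continuous on
$\prod_{n\in c}\Sigma_n$ and belongs to $V$. Fix $x\in V$ in its
domain, and let $\gamma=(x,\tau)$ be generic below $(q,x_1\cup x)$.
Then $(0,\tau)$ is also generic, with the same extension and the same
first part $g$. By Shoenfield's theorem, in $V[\gamma]$ the continuous
function $F\rs[r]$ still satisfies (\ref{split}) and still selects a
member of $\cR_{\gamma'}$ for each $\gamma'\in[r]$. Applying
(\ref{forced}) to both generic functions and subtracting gives
\[
\Psi(x)=\pi\bigl(F(x,\tau)-F(0,\tau)\bigr)=\pi(\Theta(x)).
\]
For any $q'\le q$ we could have taken $g\supset q\sqcup q'$. So $q$
forces in $\Ph$ that $\dot\Psi(x)=\pi(\Theta(x))$. Since $\Ph$ adds no
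reals, $q$ forces that $\Theta$ lifts $\dot\Psi$ on
$\prod_{n\in c}\Sigma_n$.

Finally, replacing each coordinate by its first nearest point in
$\Sigma_n$ is a Borel map from the unit ball of $\prod_{n\in c}A_n$ to
$\prod_{n\in c}\Sigma_n$. It moves each element by a member of
$\bigoplus_nA_n$. Its composition with $\Theta$ is the required
lifting, and $q$ was found below an arbitrary $\bar p$.
\end{proof}

\section{The automorphisms of $\pnf$ remain trivial}

The next lemma is the reason for ignoring summable errors. Like
\cite[Lemma 5.1]{Dow}, it looks for single coordinates that change a
value of the name. It is also a forcing version of the generic
ergodicity of the summable ideal, familiar from turbulence
\cite{Hjorth}. For $s\subset\N$, let $g^s$ be $g$ with its values on
$s$ reversed.

\begin{lemma}\label{pivot}
Let $p\in\Sh$ and let $F:[p]\to\N^\N$ be continuous. Suppose that
$p\Vdash F(\dot g)=^*F(\dot g^s)$ for each $s\subset\fr(p)$ in $V$ of
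finite measure. Then $p\Vdash F(\dot g)\in V$.
\end{lemma}

\begin{proof}
By a string we mean a finite initial segment of a member of $[p]$.
Suppose that some string determines $F(\cdot)(n)$ for all but finitely
many $n$. A finite modification of $g$ extends this string, so
$F(g)\in V$.

Assume then that there is no such string. A non-constant function on a
finite cube takes different values at two adjacent vertices. So for
each string $t$ there are $n>|t|$ and strings $t^\frown v$,
$t^\frown v^*$ of equal length that differ in exactly one place and
determine different values of $F(\cdot)(n)$. By compactness we may
assume that every string of this length determines $F(\cdot)(n)$.

We build conditions $q,q'\supset p$ with the same domain by initial
segments, in $\omega$ rounds. A round begins by copying $p$ on an
interval in which $\fr(p)$ has measure at least $1$. It then performs
one step for each assignment $\tau$ to the finitely many coordinates
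left free so far. Suppose that this is the $j$-th step overall. Extend
both segments by the same values, consistently with $p$, until their
length exceeds $2^j$. Filling in $\tau$ turns the segments of $q$ and
$q'$ into strings $t$ and $t'$. Choose $n,v,v^*$ for $t$ as above. The
value of $F(\cdot)(n)$ determined by $t'^\frown v$ differs from the
value determined by one of $t^\frown v$ and $t^\frown v^*$. Append $v$
to $q'$, and append the corresponding one of $v,v^*$ to $q$.

The $j$-th step creates at most one disagreement, at a coordinate of
measure less than $2^{-j}$. So $s=\delta(q,q')$ is a subset of
$\fr(p)$ of finite measure. For any $g\supset q$, each round supplies
an $n$ with $F(g)(n)\ne F(g^s)(n)$, and these $n$ tend to infinity.
Thus $q$ forces $F(\dot g)\ne^*F(\dot g^s)$, a contradiction.
\end{proof}

\begin{theorem}\label{rigid}
In $W$, every automorphism of $\pnf$ is trivial.
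\end{theorem}

\begin{proof}
Let $\Phi\in W$ be an automorphism and let
$\Phi_*:\mathcal P(\N)\to\mathcal P(\N)$ lift it. Let $\triv(\Phi)$ be
the set of $a\subset\N$ for which there is a partial injection $f_a$
from $\N$ into $a$ with $\Phi_*(x)=^*f_a^{-1}[x]$ for all
$x\subset a$. Fix the functions $f_a$ in $W$. For all $x\subset\N$ in
$W$ we have
\begin{equation}\label{trace}
\Phi_*(x)\cap\dom(f_a)=^*f_a^{-1}[x].
\end{equation}
Any two functions $f_a,f_b$ disagree at only finitely many points.
Otherwise there is an infinite set $e$ in their common domain with
$f_a[e]\cap f_b[e]=\emptyset$, and $x=f_a[e]$ violates (\ref{trace}).

We first prove the following.
\begin{enumerate}
\item[$(\dagger)$] If $\langle e_j:j\in\N\rangle\in V[g]$ is a
sequence of infinite subsets of $\N$, then there is
$a\in\triv(\Phi)$ such that $\dom(f_a)\cap e_j$ is infinite for every
$j$.
\end{enumerate}
Since $\Sh$ is $\omega^\omega$-bounding, there is a partition $E\in V$
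such that each $e_j$ meets almost every $E_n$. Extend $\Phi^{-1}$ to
an automorphism of $\pi(\ell_\infty)$, and apply Theorem \ref{local}
to $\Phi^{-1}\circ\pi$ with $A_n=\ell_\infty(E_n)$. We get an infinite
$c$ and a Borel lifting $\Theta$. Put $b=\bigcup_{n\in c}E_n$. Send
$x\subset b$ to the set of indices at which the diagonal entry of
$\Theta(1_x)$ has modulus greater than $1/2$. This is a Borel lifting
of $\Phi^{-1}$ on $\mathcal P(b)$. By Proposition \ref{known}(5),
$b=^*\dom(f_a)$ for some $a\in\triv(\Phi)$. This proves $(\dagger)$.

Following \cite{Vel93}, we consider the incompatibility graph on
$\{f_a:a\in\triv(\Phi)\}$. Suppose that it has a clique of size
$\aleph_1$ in $W$. The clique is in $V$, so by (c) there is
$x\subset\N$ such that uncountably many of the functions
$1_x\circ f_a$ are pairwise incompatible. By (\ref{trace}) each of
them agrees with $1_{\Phi_*(x)}$ beyond some integer $m$. Two of them
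have the same $m$ and the same restriction to $m$, so they are
compatible. Thus there is no such clique.

By (b) there are functions $f^j\in\N^\N$ $(j\in\N)$ in $V[g]$ such
that each $f_a$ is contained in some $f^j$. One of them almost extends
every $f_a$. If not, choose $b_j\in\triv(\Phi)$ so that the set $e_j$
of points where $f_{b_j}$ and $f^j$ disagree is infinite. Take $a$
from $(\dagger)$ and $j$ with $f_a\subset f^j$. Then $f_a$ and
$f_{b_j}$ disagree at infinitely many points, which is impossible.

So let $f\in V[g]$ almost extend every $f_a$. This property refers
only to $\Phi$, and by $(\dagger)$ it determines $f$ mod finite. Choose
$p\subset g$ and a continuous $F$ such that $p$ forces that
$F(\dot g)$ is, mod finite, the unique function with this property for
$\dot\Phi$. Here $\dot\Phi$ is a $\Ph$-name for $\Phi$. By
(\ref{same}), the hypothesis of Lemma \ref{pivot} holds. Hence
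$f\in V$.

For each $x\subset\N$ in $W$, (\ref{trace}) shows that
$\Phi_*(x)\mathbin{\triangle}f^{-1}[x]$ is almost disjoint from every
$\dom(f_a)$. By $(\dagger)$ it is finite. So $x\mapsto f^{-1}[x]$ is a
continuous lifting of $\Phi$ in $W$, and $\Phi$ is trivial by
Proposition \ref{known}(5).
\end{proof}

\section{The outer automorphism group}

We now show that in $W$ the embedding of Lemma \ref{threads} is onto,
and we count the threads. The reductions in the first lemma follow
those of \cite{Farah}. We also normalize the image of the shift, so
that we can take logarithms.

\begin{lemma}\label{onto}
In $W$, every automorphism $\Phi$ of $\cQ$ has the form
$\Ad v\circ\Phi_{\mathbf h}$ for a unitary $v$ and a thread
$\mathbf h$.
\end{lemma}

\begin{proof}
Let $E'$ be the partition with $|E'_n|=n+1$. By Theorem \ref{local}
and Proposition \ref{known}(3), there are an infinite $c$ and a
unitary $v$ such that $\Phi=\Ad v$ on $\pi(\cD_c[E'])$. Given any
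partition $E$, choose an isometry $J$ with
$J\cD[E]J^*\subset\cD_c[E']$. Put $j=\pi(J)$ and $w=\Phi(j)^*vj$. For
$a\in\pi(\cD[E])$ we have
\[
\Phi(a)=\Phi(j)^*\Phi(jaj^*)\Phi(j)=waw^* .
\]
In particular $ww^*=1$, and also $w^*w=j^*v^*\Phi(jj^*)vj=1$. Thus
$\Phi$ is inner on every $\cD[E]$.

By composing with an inner automorphism, we may assume that $\Phi$
fixes $\pi(\ell_\infty)$ pointwise. Let $S$ be the unilateral shift.
Since $\pi(S)$ normalizes $\pi(\ell_\infty)$, the unitary
$\Phi(\pi(S))\pi(S)^*$ commutes with $\pi(\ell_\infty)$. By
Proposition \ref{known}(4), $\Phi(\pi(S))$ is the image of a weighted
shift with weights of modulus $1$. Such a shift is $uSu^*$ for a
unitary $u\in\ell_\infty$. After composing with $\Ad\pi(u^*)$, we may
assume that $\Phi$ also fixes $\pi(S)$.

Fix $E$. By Proposition \ref{known}(4) again, $\Phi=\Ad\pi(u)$ on
$\pi(\cD[E])$ for some unitary $u\in\ell_\infty$. Let $b$ be the set
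of $n$ such that $n$ and $n+1$ lie in the same interval of $E$. The
operator $S1_b$ is in $\cD[E]$ and its image is fixed by $\Phi$. So
$u(n+1)\overline{u(n)}\to1$ along $b$. Multiplying $u$ by a constant
on each interval of $E$ does not change its action on $\cD[E]$, so we
may arrange that $u(n+1)=u(n)$ for $n\notin b$. Then $u=e^{ih_E}$ for
some $h_E\in\cO$.

Suppose that $E\le^*E''$, and let $\bar E$ be the common refinement of
these two partitions. The unitary $u_{h_E-h_{E''}}$ commutes with
$\pi(\cD[\bar E])$, so $h_E-h_{E''}\in\cO_{\bar E}$. Almost every
interval of $E$ is the union of at most two intervals of $\bar E$, so
$h_E-h_{E''}\in\cO_E$. Thus $\mathbf h=\langle h_E\rangle_E$ is a
thread. The automorphisms $\Phi$ and $\Phi_{\mathbf h}$ agree on all
the algebras $\pi(\cD[E])$, and these span $\cQ$.
\end{proof}

\begin{lemma}\label{count}
In $W$ there are at most $\aleph_2$ threads.
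\end{lemma}

\begin{proof}
We use a variant of the graph with which coherent families are
trivialized in \cite{Farah}. Consider the Polish space of pairs
$(E,h)$, where $E$ is a partition and $h\in\mathbb R^\N$. For
$\ell\ge1$, join $(E,h)$ to $(E',h')$ in the $\ell$-th graph if
$\osc(h-h',E_n\cap E'_m)>1/\ell$ for some $n,m$ with
$E_n\cap E'_m\ne\emptyset$. This is an open graph.

Let $\mathbf h\in W$ be a thread. We check that the pairs $(E,h_E)$
contain no uncountable clique in $W$. Let $X$ be a set of $\aleph_1$
partitions. By MA it has an upper bound $\bar E$. For $E\in X$ choose
a left endpoint $m_E$ of an interval of $E$ such that $h_E-h_{\bar E}$
has oscillation less than $1/(2\ell)$ on each interval of $E$ from
$m_E$ on. There are distinct $E,E'\in X$ such that $m_E=m_{E'}$ and
$|h_E-h_{E'}|<1/(2\ell)$ on $[0,m_E)$. Their pairs are not joined.

Now work in $V[g]$. By properness, any countably many partitions from
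$V$ have an upper bound in $V$. So by (b) there is a closed set
$Y_\ell$, independent in the $\ell$-th graph, such that
$(E,h_E)\in Y_\ell$ for a cofinal set of partitions $E\in V$.

The sequence $\langle Y_\ell\rangle_\ell$ determines $\mathbf h$.
Indeed, suppose that it also serves for $\mathbf h'\in W$, and fix
$E\in V$ and $\ell$. Choose $E',E''\ge^*E$ with $(E',h_{E'})$ and
$(E'',h'_{E''})$ in $Y_\ell$. Almost every $E_n$ is the union of at
most three intervals, each of which lies in one interval of $E'$ and
in one interval of $E''$. Therefore
\[
\limsup_n\osc(h_E-h'_E,E_n)
=\limsup_n\osc(h_{E'}-h'_{E''},E_n)\le3/\ell .
\]
Since $\ell$ was arbitrary, $h_E-h'_E\in\cO_E$.

Thus in $V[g]$ the set $\cL^W$ injects into the reals, and by Lemma
\ref{fusion} the reals inject into $\aleph_2^V$. The poset $\Sh$ has
size $\aleph_2$, so $\aleph_3^V$ is still a cardinal in $V[g]$. Hence
$|\cL|\le\aleph_2$ in $W$.
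\end{proof}

\begin{theorem}\label{main}
In $W$, the group $\Out(\cQ)$ is isomorphic to $(\mathbb R,+)$. In
particular $\cQ$ has outer automorphisms, but only $\mathfrak c$
automorphisms in all.
\end{theorem}

\begin{proof}
By Lemmas \ref{threads} and \ref{onto}, $\Out(\cQ)$ is isomorphic to
the additive group of the real vector space $\cL/\cL_0$. This space is
non-zero by Theorem \ref{outer}, and it has at most
$\aleph_2=\mathfrak c$ elements by Lemma \ref{count}. So, like
$\mathbb R$, it has dimension $\mathfrak c$ over $\mathbb Q$. The last
assertion follows because there are $\mathfrak c$ inner automorphisms.
\end{proof}

\end{document}
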